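\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\def\pr{\operatorname{pr}}
\def\diam{\operatorname{diam}}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\maM{\mathcal M}
\def\maN{\mathcal N}
\def\maO{\mathcal O}
\def\maS{\mathcal S}
\def\hN{\widehat N}

\begin{document}

\title[Property (T) in all degrees]{A three-dimensional group with\\ Kazhdan's property in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the following non-vanishing problem: must an infinite group of finite cohomological dimension have non-zero cohomology, in some positive degree, with coefficients in some unitary representation? We show that the answer is no, already in dimension three.

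In their work on arithmetic groups, Uri Bader and Roman Sauer say that a group $G$ has property $[T_n]$ if $H^j(G;\pi)=0$ for $1\leq j\leq n$ and every unitary representation $\pi$ \cite{BS, BSsurvey}, see also \cite{BN, DGLT}. For $n=1$ this is Kazhdan's property (T). The standard examples with $n>1$ are lattices in semisimple groups and groups acting on thick buildings \cite{Garland, DJ, BS}. For these groups the vanishing stops at the latest at the dimension of the building or near the middle dimension of the symmetric space. For many higher rank lattices, \emph{every} unitary representation has non-zero cohomology in some degree \cite{BGGS}. For the regular representation alone, the problem is a form of the zero-in-the-spectrum question \cite{Gromov, Lott, Lueck}. Sauer and Thumann \cite{ST} found groups of type $F_\infty$ without any $\ell^2$-homology, but these have infinite cohomological dimension, a point stressed in \cite[Section 4]{BGGS}.

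Here is our result. Cohomology is always unreduced.

\begin{theorem}\label{Main}
There is an infinite, finitely generated, simple group $G$ with a three-dimensional classifying space such that
$$
H^n(G;\pi)=0\quad\text{for all } n\geq 1 \text{ and all unitary representations }\pi.
$$
\end{theorem}

So $G$ is torsion-free, it has $[T_n]$ for every $n$, and $H^*(G;\ell^2G)=0$. There is little room for improvement: the classifying space cannot be finite, and it cannot be a $2$-complex with finite $1$-skeleton (Remark \ref{Sharp}).

The group $G$ is a limit of quotients of a two-dimensional hyperbolic Kazhdan group $Q$. Limits of this kind go back to Gromov and Ol'shanskii \cite{Olshanskii}, and their homology is controlled for instance in \cite{FFS}. The usual quotients only add $2$-cells, which cannot kill $H^2$. We have to add $3$-cells, and this raises three difficulties.

\begin{enumerate}
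\item The $3$-cells must kill $H^2(Q;\pi)$ exactly and create no $H^3$. Their coboundary therefore has to be an isomorphism on a piece of $H^2$ which contains $H^2(Q;\pi)$.
\item This must happen for all unitary representations at once.
\item The new complex must be aspherical with hyperbolic fundamental group, so that the step can be repeated.
\end{enumerate}

Let us indicate how they are overcome. We enlarge the classifying space of $Q$ to a complex $W$, and we construct a negatively curved $2$-complex $T$ with two maps $c,f:T\to W$. The map $c$ has a very large degree $p$ over each $2$-cell, as in the construction of Pontryagin surfaces, and it is an isomorphism on $H^2$. The map $f$ is a randomly labelled immersion, in the spirit of \cite{GromovRandom}, and it satisfies a small cancellation condition. The $3$-cells are those of $T\times[0,1]$, glued to $W$ by $c$ and $f$. Their coboundary is identified with an operator $1-M$, where $M$ is an average over $p$ sheets. Property (T) of $Q$ is then used to obtain $\|M\|<1$. Many new classes appear in degree two, but they are killed at the next step.\\

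The paper is organized as follows. Section \ref{Review} collects the small cancellation theory that we need. Section \ref{Tori} shows that the spaces obtained by the above gluing are aspherical and have hyperbolic fundamental groups. Section \ref{Models} provides the negatively curved complexes and the immersions between them. In Section \ref{Killing} we kill the second cohomology of a given group, and we deduce Theorem \ref{Main} in Section \ref{Limit}.\\

Our group is not finitely presented. We do not decide whether an infinite group with a finite classifying space can have vanishing cohomology for all unitary representations \emph{without invariant vectors}.

\section{Review of small cancellation over hyperbolic graphs}\label{Review}

The results of this section are known in various forms, see \cite{Olshanskii, Coulon, DGO, Sun, CMM}. We give proofs because we need constants which do not depend on the group. The method is the windmill argument of Dahmani, Guirardel and Osin, written in terms of projections as in \cite{CMM}.

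\subsection{Projections}

Let $X$ be a connected $\delta$-hyperbolic graph, not necessarily locally finite. For a set of vertices $U$, let $\pr_U(x)$ be the set of points of $U$ nearest to $x$, and put
$$
d_U(A,B)=\diam\big(\pr_U(A)\cup\pr_U(B)\big).
$$
This satisfies the triangle inequality. We call a path \emph{taut} if each of its subpaths is at most twice as long as the distance between its ends. Fix $\kappa\geq 10\delta+1$. By thinness of polygons and the Morse lemma, there is $\theta_0=\theta_0(\delta,\kappa)\geq 1$ such that the following classical facts hold for all $\theta\geq\theta_0$ and all $\kappa$-quasiconvex sets $U,V$.
\begin{enumerate}
\item[(H1)] $d_U(x,x')\leq d(x,x')+\theta$.
\item[(H2)] If $d_U(x,x')\geq\theta$, every taut path from $x$ to $x'$ passes within $\theta$ of each point of $\pr_U(x)\cup\pr_U(x')$.
\item[(H3)] If $d(U,V)\geq\theta$, then $\diam\pr_U(V)\leq\theta$.
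\item[(H4)] For every $x$, either $d(\pr_U(x),\pr_U(V))\leq\theta$ or $d(\pr_V(x),\pr_V(U))\leq\theta$.
\item[(H5)] The hull of a set $A$, i.e. the union of the geodesics with ends in $A$, is $\kappa$-quasiconvex, and its projection to $U$ has diameter at most $\diam\pr_U(A)+\theta$.
\end{enumerate}

Let a group $\Lambda$ act on $X$, and let $K\subset\Lambda$ be a subgroup preserving a $\kappa$-quasiconvex set $U_*$. The translates of $U_*$, indexed by $\Lambda/K$, are called \emph{members}.

\begin{definition}
We say that $(K,U_*)$ has small cancellation at scale $\theta\geq\theta_0$ if
\begin{enumerate}
\item[(S1)] $\diam\pr_U(U')\leq\theta$ for distinct members $U,U'$;
\item[(S2)] $d(y,ky)\geq 1000\,\theta$ for all $y\in U_*$ and $k\in K\smallsetminus\{1\}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{Chain}
Assume (S1). Let $U_1,\dots,U_m$ be members with $U_i\neq U_{i+1}$, and set $U_0=\{x\}$, $U_{m+1}=\{x'\}$. Suppose that $d_{U_i}(U_{i-1},U_{i+1})\geq 20\theta$ for $1\leq i\leq m$. Then:
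\begin{enumerate}
\item $d_{U_i}(x,U_{i-1})\leq3\theta$ and $d_{U_i}(x',U_{i+1})\leq 3\theta$ for $1\leq i\leq m$. In particular $x\neq x'$ if $m\geq1$.
\item For every other member $U$ there is $0\leq i\leq m$ with $d_U(x,x')\leq d_U(U_i,U_{i+1})+6\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (H1), (H4) and (S1), we have $\min\{d_U(z,U'),d_{U'}(z,U)\}\leq3\theta$ for distinct members $U,U'$ and any vertex $z$. If $d_{U_i}(x,U_{i-1})\leq3\theta$ and $i<m$, then $d_{U_i}(x,U_{i+1})\geq17\theta$, hence $d_{U_{i+1}}(x,U_i)\leq3\theta$. The first item follows by induction and symmetry, and it gives $d_{U_i}(x,x')\geq14\theta$.

So for each $1\leq i\leq m$, one of $d_{U_i}(x,U)$ and $d_{U_i}(x',U)$ exceeds $3\theta$. Therefore one of $d_U(x,U_i)$ and $d_U(x',U_i)$ is at most $3\theta$. For the second item, take the largest $i\leq m$ with $d_U(x,U_i)\leq3\theta$.
\end{proof}

\subsection{Normal closures and asphericity}

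For a normal subgroup $N$ of $K$, we denote by $\hN$ its normal closure in $\Lambda$, and we write $N_U=gNg^{-1}$ for $U=gU_*$.

\begin{proposition}\label{Windmill}
Assume that $(K,U_*)$ has small cancellation at scale $\theta$. Then for every normal subgroup $N$ of $K$:
\begin{enumerate}
\item $\hN$ is the free product of the groups $N_U$, where $U$ runs over a suitable set of representatives of the $\hN$-orbits of members, and $\hN\cap K=N$.
\item For every vertex $x$ and $g\in\hN\smallsetminus\{1\}$, there are a member $U$ and $n\in N_U\smallsetminus\{1\}$ with $d_U(nx,gx)\leq24\theta$. In particular $d_U(x,gx)\geq976\theta$, and $\hN$ acts freely on the vertices.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $N\neq1$. A \emph{windmill} consists of a non-empty $\kappa$-quasiconvex set $V$ and a set $\maS$ of members with the following properties. The group $H=\langle N_U,\ U\in\maS\rangle$ preserves $V$ and $\maS$; it is the free product of the $N_U$ over a set $\maO$ of representatives of $\maS/H$; and $\diam\pr_U(V)\leq18\theta$ for all $U\notin\maS$. We start with $V=\{x\}$ and $\maS=\emptyset$, and we explain how to enlarge a windmill.

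Let $\maN$ be the set of members $U\notin\maS$ with $d(U,V)\leq\theta$. An element of $H$ which fixes $U\in\maN$ preserves $\pr_U(V)$, so it is trivial by (S2). Thus $H$ acts freely on $\maN$, and
\begin{equation}\label{Free}
\big(\mathop{*}_{U\in\maN}N_U\big)\rtimes H\;\cong\; H*\big(\mathop{*}_{U\in\maN/H}N_U\big).
\end{equation}
Let $H'$ be the image of this group in $\Lambda$. Consider a word $g=n_1\cdots n_mh$ with $h\in H$ and $n_i\in N_{U'_i}\smallsetminus\{1\}$, where $U'_i\in\maN$ and $U'_i\neq U'_{i+1}$. Put $V_i=n_1\cdots n_iV$ and $U_i=n_1\cdots n_iU'_i$, and let $U_0=\{z\}$, $U_{m+1}=\{z'\}$ with $z\in V_0=V$ and $z'\in V_m$. Both $U_i$ and $U_{i+1}$ are within $\theta$ of $V_i$, so by (H1) and (S1),
$$
d_{U_i}(U_{i-1},V_{i-1})\leq21\theta\quad\text{and}\quad d_{U_i}(U_{i+1},V_i)\leq21\theta .
$$
Since $d_{U_i}(V_{i-1},V_i)\geq1000\theta$, Lemma \ref{Chain} applies. If $m\geq1$, we get $gV\cap V=\emptyset$. Hence the group \eqref{Free} embeds in $\Lambda$. With $z'=gx$, we also get
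\begin{equation}\label{Green}
d_{U_1}(n_1x,gx)\leq d_{U_1}(V_1,U_2)+d_{U_1}(U_2,gx)\leq24\theta .
\end{equation}

Put $\maS'=H'(\maS\cup\maN)$. A member $U\notin\maS'$ is at distance more than $\theta$ from each $V_i$. So (H1), (H3) and (S1) give $d_U(U_i,U_{i+1})\leq7\theta$, and Lemma \ref{Chain} gives $\diam\pr_U(H'V)\leq13\theta$. Let $V'$ be the hull of the $1$-neighbourhood of $H'V$. By (H1) and (H5), $\diam\pr_U(V')\leq18\theta$. Distinct non-trivial factors of a free product are not conjugate, so $\maO$ together with representatives of $\maN/H$ represents each $H'$-orbit in $\maS'$ once. Thus $(V',\maS')$ is a windmill.

When we iterate, every member eventually enters $\maS$. This gives the free product decomposition. The group $\hN\cap K$ normalizes the free factor $N$, so it equals $N$. For the second item, apply \eqref{Green} at the step where $g$ appears.
\end{proof}

\begin{corollary}\label{Pushout}
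Under the same assumption, let $T\to W$ be a map of aspherical complexes inducing $K\subset\Lambda$, and let $T\to E$ be a map to an aspherical complex inducing $K\to K/N$. Then the homotopy pushout $E\cup_TW$ is aspherical, its fundamental group is $\Lambda/\hN$, and $\pi_1E$ injects into it.
\end{corollary}

\begin{proof}
The assertions on fundamental groups follow from van Kampen's theorem and $\hN\cap K=N$. Up to homotopy, the universal cover is obtained from a $K(\hN,1)$ by coning off one $K(N_U,1)$ for each orbit of members. It is acyclic by the free product decomposition and the Mayer--Vietoris sequence.
\end{proof}

The next statement is Ol'shanskii's quotient construction \cite{Olshanskii}, together with asphericity; compare \cite[Section 4]{FFS}.

\begin{lemma}\label{Absorb}
Let $Y$ be a finite aspherical complex with hyperbolic fundamental group, and let $H\subset\pi_1Y$ be a non-cyclic subgroup. One can attach finitely many $2$-cells to $Y$ so that the result $Y'$ is aspherical, $\pi_1Y'$ is hyperbolic and non-cyclic, and $H$ maps onto $\pi_1Y'$.
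\end{lemma}

\begin{proof}
By induction on a finite generating set, it is enough to bring one element $t\notin H$ into the image of $H$, while keeping a given non-trivial commutator of $H$ non-trivial. By \cite[Theorem C]{Kapovich}, $H$ contains a free group $F=\langle a,b\rangle$ which is malnormal and quasiconvex in $\pi_1Y$. Its cosets then satisfy (S1) in the Cayley graph, at some fixed scale. Put
$$
w=ab^{n+1}ab^{n+2}\cdots ab^{2n},\qquad K=N=\langle tw\rangle,
$$
and let $U_*$ be the line labelled by the powers of $tw$. Below, $C$ denotes constants independent of $n$.

Consecutive $w$-segments of $U_*$ lie in distinct cosets of $F$. For large $n$, Lemma \ref{Chain} and (H2) thus show that $U_*$ is a quasigeodesic with constants independent of $n$. So non-trivial elements of $K$ move its points by at least $n^2/C$. If $\diam\pr_{U_*}(gU_*)>Cn$ with $C$ large enough, then a $w$-segment of $U_*$ and one of $gU_*$ fellow travel for so long that they lie in the same coset of $F$, and share more than $4n+2$ edges in the tree of that coset. A subword of this length occurs only once in $w^{\pm1}$. So the two segments coincide and $g\in K$. For large $n$ we therefore have small cancellation at scale $\theta=Cn$.

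By Corollary \ref{Pushout}, attaching a disc along $tw$ preserves asphericity. By Proposition \ref{Windmill} and (H2), a taut word representing a non-trivial element of $\hN$ has a subword of length at least $974\theta$ which can be replaced, using one power of the relator, by a word of length at most $26\theta$. A word which is not taut can be shortened in $\pi_1Y$. In both cases the number of relations used is at most proportional to the gain in length. So the quotient has a linear Dehn function, and the given commutator survives for large $n$.
\end{proof}

\section{Mapping tori of pairs of maps}\label{Tori}

For cellular maps $c,f:T\to W$, we set
$$
\maM(c,f)=\big(W\sqcup T\times[0,1]\big)\big/\big((y,0)\sim c(y),\ (y,1)\sim f(y)\big).
$$
The map $c$ will be far from injective on fundamental groups, so this is not a graph of spaces in the usual sense. Small cancellation for $f$ makes up for this.

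\begin{assumption}\label{Setting}
The complexes $T$ and $W$ are finite and aspherical, and $Y\subset W$ is an aspherical subcomplex whose fundamental group $Q$ is hyperbolic and injects into $\Lambda=\pi_1W$. Let $X$ be the universal cover of $W$ with each lift of $Y$ collapsed to a point, and let $d$ be the metric of its $1$-skeleton. We require that:
\begin{enumerate}
\item $X$ satisfies a linear isoperimetric inequality.
\item The map $f$ lifts to an isomorphism of $\widetilde T$ onto a quasi-isometrically embedded subcomplex $U_*$ of $X$, and $(K,U_*)$, with $K=f_*\pi_1T$, has small cancellation at some integer scale $\theta$.
\item The map $c_*:\pi_1T\to\Lambda$ is onto, and a lift $\tilde c:U_*\to X$ satisfies $d(\tilde cy,\tilde cy')\leq\theta+d(y,y')/10$ on vertices.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{Torus}
Under Assumption \ref{Setting}, the complex $\maM=\maM(c,f)$ is aspherical, the group $\pi_1\maM$ is hyperbolic, and $Q$ injects into it.
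\end{theorem}

\begin{proof}
\emph{Asphericity.} The infinite cyclic cover of $\maM$ consists of copies $W_n$ of $W$, with a cylinder glued by $c$ to $W_n$ and by $f$ to $W_{n+1}$. Let $E_n$ be the part between $W_0$ and $W_n$. Suppose that $E_n$ is aspherical and that $\pi_1W_n\to\pi_1E_n$ is onto, as is the case for $n=0$. Then $c$ induces a surjection $K\to\pi_1E_n$; let $N_n$ be its kernel. By Corollary \ref{Pushout}, $E_{n+1}$ is aspherical, $\pi_1E_{n+1}=\Lambda/\hN_n$, and $\pi_1E_n$ injects into this group. Every compact subset of the cover lies in a translate of some $E_n$, so $\maM$ is aspherical. Moreover, the kernel of $\Lambda\to\pi_1\maM$ is $\hN$, where $N$ is the increasing union of the $N_n$. Since $\hN$ acts freely on the vertices of $X$, it meets $Q$ trivially.

\emph{Hyperbolicity.} Let $\Omega$ be the universal cover of $\maM$ with each lift of $Y$ collapsed to a point. We prove that $\Omega$ satisfies a linear isoperimetric inequality. This says that $\pi_1\maM$ is hyperbolic relative to $Q$, and it is then hyperbolic because $Q$ is \cite[Corollary 2.41]{Osin}.

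The space $\Omega$ is a tree of copies of $X/\hN$, called levels. Each level carries one cylinder attached by $c$. It also carries one cylinder attached by $f$ for each $\hN$-orbit of members, and we say that these lead backwards. We give length $1$ to the edges in the levels and length $100\theta$ to the other edges, which we call vertical. Let $\alpha$ be a path in $X$ between two vertices $y,y'$ of a member. We can \emph{pull back} $\alpha$, that is, replace it by a vertical edge, a path of length at most $\theta+d(y,y')/10$ in the previous level, and a second vertical edge. By Assumption \ref{Setting}, this homotopy has area $O(|\alpha|+1)$.

It is enough to show that every non-constant loop $\omega$ can be replaced by one or two loops of smaller total length, using an area at most proportional to the gain. There is a level from which $\omega$ only leaves backwards. Write $\omega=\beta_0\eta_1\beta_1\cdots\eta_m\beta_m$, where the $\beta_i$ lie in that level and the $\eta_i$ are the excursions out of it. We lift the $\beta_i$ to $X$ one after the other, so that $\beta_i$ goes from $y_i$ to $x_{i+1}$, in the following way. Choose $y_0=x$ arbitrarily. The excursion $\eta_i$ determines a member $U_i\ni x_i$, and its end determines an $N_{U_i}$-orbit in $U_i$. Let $y_i$ be a point of this orbit nearest to $x_i$. At the end we have $x_{m+1}=gx$ with $g\in\hN$. Consider the following cases.
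\begin{enumerate}
\item[(a)] Some $\beta_i$ is not taut. Replace the offending subpath by a geodesic.
\item[(b)] $d(x_i,y_i)\leq100\theta$. Replace $\eta_i$ by a geodesic from $x_i$ to $y_i$. Remove the first and last edges of $\eta_i$, and close up the rest by a path of length at most $11\theta$ to form a second loop. The gain is at least $89\theta$ and the area is bounded.
\item[(c)] $U_i=U_{i+1}$. Pull back $\beta_i$ and cancel two pairs of vertical edges.
\item[(d)] $d_{U_i}(y_i,x_{i+1})\geq20\theta$. By (H2), an initial subpath $\beta'$ of $\beta_i$ of length at least $18\theta$ ends within $\theta$ of $U_i$. Join its end to $U_i$, pull back, and cancel one pair of vertical edges. The gain is at least $|\beta'|/2$. The case $d_{U_i}(y_{i-1},x_i)\geq20\theta$ is symmetric.
\item[(e)] $d_U(y_i,x_{i+1})\geq300\theta$ for some member $U$. A subpath $\beta'$ of $\beta_i$ of length at least $296\theta$ has both ends within $\theta$ of $U$. Joining them to $U$ and pulling back, we replace $\beta'$ by a path of length at most $204\theta+|\beta'|/10$. The gain is at least $|\beta'|/5$.
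\end{enumerate}
Suppose that none of these cases occurs, and put $U_0=\{x\}$, $U_{m+1}=\{gx\}$. Then $d_{U_i}(x_i,U_{i-1})$ and $d_{U_i}(y_i,U_{i+1})$ are at most $21\theta$, while $d(x_i,y_i)>100\theta$. So Lemma \ref{Chain} applies and gives
$$
d_{U_i}(x,x_i)\leq24\theta,\qquad d_{U_i}(gx,y_i)\leq24\theta,\qquad d_U(x,gx)\leq308\theta
$$
for $1\leq i\leq m$ and for every member $U$ other than the $U_i$. Also $g\neq1$, by that lemma if $m\geq1$ and by tautness if $m=0$. Let $U$ and $n\in N_U$ be given by Proposition \ref{Windmill}. Then $U=U_i$ for some $i$, and $d(nx_i,y_i)\leq72\theta$. This contradicts the choice of $y_i$.
\end{proof}

\section{Negatively curved models and their immersions}\label{Models}

In this section we replace a simplicial $2$-complex $Z$ of bounded degree by a negatively curved complex $T(Z)$. We then immerse $T(Z)$, with short self-overlaps, in a complex $P$ which may be much smaller than $Z$. We use the link condition and the standard properties of local isometries from \cite{BH}. Geodesics are local geodesics.

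\subsection{The complexes $T(Z)$}

Let $\widetilde S$ be the plane tiled by squares with twelve squares at each vertex. It is the tiling of a Fuchsian reflection group, and it folds onto one square $[-1,1]^2$. We metrize it by making each square a regular hyperbolic square with angles $\pi/3$, so that $\widetilde S$ is CAT$(-1)$. The edges have length between $1$ and $2$, and they are alternately horizontal and vertical around a vertex.

In any square complex with a folding $(u_1,u_2)$ onto $[-1,1]^2$, the components of $\{u_j=0\}$ are called \emph{$j$-walls} and those of $\{u_j\neq0\}$ are called \emph{$j$-regions}. Horizontal edges cross $1$-walls. The walls cut each square into four \emph{tiles}, and we use this finer cell structure.

Fix an integer $\ell\geq1$. Choose in $\widetilde S$ a tripod whose legs consist of $\ell$ horizontal edges, with four squares between any two legs at the centre, and six squares on each side of a leg at its other vertices. It is convex. It lies in a single $2$-region, and its vertices lie in distinct $1$-regions.

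The stabilizers of regions act cocompactly on them. So they are finitely generated, and therefore separable in the reflection group \cite{Scott}. It follows that there is an orientation preserving normal subgroup $\Pi$ of finite index such that every non-trivial element of $\Pi$ moves every point by more than $10\ell$, and distinct regions at distance at most $10\ell$ are never $\Pi$-equivalent. Put $S=\widetilde S/\Pi$. Cutting $S$ open along the tripod, we get a connected oriented surface $A$. Its boundary is a triangle, each side of which runs out and back along one leg.

A simplicial complex is \emph{tripartite} if its vertices have types $0,1,2$ and adjacent vertices have different types. Number the corners of $A$ by $0,1,2$. For a tripartite complex $Z$, let $T(Z)$ be obtained by replacing each edge by the corresponding side of $A$, and each triangle by a copy of $A$, called a \emph{block}. The union of the replaced edges is the \emph{graph} of $T(Z)$. There is a natural map $T(Z)\to S$. A region of $T(Z)$ is \emph{small} if the region of $S$ below it does not contain the centre of the tripod.

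\begin{lemma}\label{TZ}\
\begin{enumerate}
\item $T(Z)$ is locally CAT$(-1)$. A type preserving simplicial map $Z\to Z'$ which is injective on closed stars induces a local isometry $T(Z)\to T(Z')$, and this is injective on each small region.
\item $T(Z)$ has no closed geodesic of length at most $\ell$. A geodesic of length at most $\ell$ is a union of at most four arcs, each of which lies in one block or one replaced edge and maps to a geodesic of $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a vertex of a square lying on the graph, each block contributes to the link an arc of length at least $4\pi/3$. Two such arcs with the same ends have length at least $2\pi$ each. This gives the link condition and the local isometry. A region of $S$ which does not contain the centre meets at most one leg, by the choice of $\Pi$. So a small region lies in one block, or in the union of one replaced edge and the blocks containing it. This proves the first item.

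Consider a geodesic arc of length at most $\ell$ which meets the graph exactly at its ends. Its image in $S$ lifts to a geodesic of $\widetilde S$ with both ends on the same lift of the tripod, contradicting convexity. So a geodesic of length at most $\ell$ meets the graph in a connected set. This set contains at most one point over the centre or the tips of the tripod, which gives the four arcs. A closed geodesic of length at most $\ell$ would lie in the graph or avoid it, and both are impossible.
\end{proof}

\subsection{Random labels}

Fix integers $n_0,n_1,n_2$, and let $Z_0$ be the join of the three sets $\Z/n_i$. For $q\geq1$, let $\Sigma$ be the star with $2q$ legs, indexed by $\{\pm\}\times\{1,\dots,q\}$, with its obvious map to $[-1,1]$. We define
$$
P=T(Z_0)\times_{[-1,1]^2}(\Sigma\times\Sigma).
$$
This is a complex with $q^2$ tiles over each tile of $T(Z_0)$. Its links are links of $T(Z_0)$, or complete bipartite graphs with edges of length $\pi/2$, as in a right-angled building. So $P$ is locally CAT$(-1)$.

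Let $Z\to Z_0$ be as in Lemma \ref{TZ}, with $Z$ finite. A labelling of the regions of $T(Z)$ by $\{1,\dots,q\}$ defines a lift $T(Z)\to P$. On the links at the walls this is an inclusion of a complete bipartite subgraph, so the lift is a local isometry. We label the small regions independently and uniformly at random, and we give the label $1$ to all other regions.

\begin{lemma}\label{Labels}
For every $r$ there is $s_r$, depending only on $r$, with the following property. Let $s_r\leq s\leq\ell$. The probability that two distinct parametrized geodesics of length $s$ in $T(Z)$ have the same image in $P$ is at most $C|Z|^2q^{-r}$. Here $|Z|$ is the number of simplices, and $C$ depends only on $\ell$, $S$ and the maximal degree of $Z$.
\end{lemma}

\begin{proof}
Let $\alpha\neq\alpha'$ be two such geodesics with the same image in $T(Z_0)$. Then $\alpha(t)\neq\alpha'(t)$ for all $t$. By Lemma \ref{TZ}, an arc of $\alpha$ of length $s/4$ maps to a geodesic of $S$, which we lift to $\widetilde S$. The walls of $\widetilde S$ are convex lines which cut it into bounded pieces, and $j$-walls are pairwise disjoint. So for $s_r$ large, the lift meets $r+1$ distinct $j$-regions for some $j$. These are distinct in $S$, and at most one contains the centre.

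We thus get $r$ small regions met by $\alpha$, lying over distinct regions of $S$, and $r$ corresponding regions met by $\alpha'$. Since small regions inject into $T(Z_0)$, all these $2r$ regions are distinct. Their labels agree in pairs with probability $q^{-r}$. The regions can be chosen depending only on the sequences of cells met by $\alpha$ and $\alpha'$, and there are at most $C|Z|^2$ such pairs of sequences.
\end{proof}

\section{Killing the second cohomology}\label{Killing}

\begin{definition}
A finite aspherical complex $Y$ of dimension at most $3$ is admissible if $\pi_1Y$ is an infinite hyperbolic Kazhdan group and $H^3(Y;\pi)=0$ for every unitary representation $\pi$ of $\pi_1Y$.
\end{definition}

\begin{theorem}\label{Step}
Every admissible complex $Y$ is a subcomplex of an admissible complex $Y'$ such that $\pi_1Y\to\pi_1Y'$ is onto and the restriction $H^2(Y';\pi)\to H^2(Y;\pi)$ is zero for every unitary representation $\pi$ of $\pi_1Y'$.
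\end{theorem}

The proof occupies the whole section. We put $Q=\pi_1Y$, and we write $C^2$, $Z^2$ and $B^2$ for the spaces of cellular cochains, cocycles and coboundaries, with their Hilbert norms.

\subsection{Two preliminary lemmas}

The first lemma allows us to compute $H^2(Y;\pi)$ on a $2$-complex, which need not be aspherical.

\begin{lemma}\label{TwoComplex}
After wedging finitely many discs to $Y$, there are a finite $2$-complex $Y_2$ with the same $1$-skeleton and a cellular map $Y_2\to Y$, equal to the identity on this $1$-skeleton, such that $Z^2(Y;\pi)\to C^2(Y_2;\pi)$ is an isomorphism for every unitary $\pi$. The norm of its inverse is bounded independently of $\pi$.
\end{lemma}

\begin{proof}
Let $D$ be the matrix over $\Z Q$ of the coboundary from degree $2$ to degree $3$. It is onto in the universal representation. So $DD^*$ is invertible over the maximal $C^*$-algebra of $Q$, and $R=D^*(DD^*)^{-1}$ is a limit of matrices over $\Q Q$. Wedge one disc, with one new edge, for each $3$-cell. The coboundary becomes $(D\ \ 0)$, which is the top row of
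$$
\begin{pmatrix}D&0\\1-RD&R\end{pmatrix}
=\begin{pmatrix}R&1-RD\\0&D\end{pmatrix}^{-1}.
$$
Approximating the bottom row and clearing denominators, we complete $(D\ \ 0)$ to a matrix over $\Z Q$ which is invertible over the $C^*$-algebra. Each added row is the evaluation on an integral $2$-chain of $\widetilde Y$. By the Hurewicz theorem, this chain is represented by a disc with boundary in the $1$-skeleton. These discs are the $2$-cells of $Y_2$.
\end{proof}

\begin{lemma}\label{KazhdanSets}
There is an integer $a$ such that for every $q\geq2$ there is a non-empty subset $E\subset Q$ with $|E|\leq q^a$ and
$$
\Big\|\sum_{e\in E}\pi(e)\Big\|\leq q^{-11}|E|
$$
for all unitary representations $\pi$ of $Q$ without non-zero invariant vectors.
\end{lemma}

\begin{proof}
Choose a finite set $F\subset Q\smallsetminus\{1\}$ such that $F^{-1}F$ generates $Q$. Choose a maximal cyclic subgroup $\langle g\rangle$ containing no non-trivial element of $F\cup F^{-1}F$. For large $k$, the usual ping-pong argument shows that the products of $n$ elements of $E_1=Fg^k$ are pairwise distinct, for every $n$. Since $E_1^{-1}E_1$ generates $Q$, property (T) bounds the norm of the average of $\pi$ over $E_1$ by a constant less than $1$. Take $E=E_1^n$ with $n$ proportional to $\log q$.
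\end{proof}

\subsection{Construction of $W$, $T$, $c$ and $f$}

The order in which the parameters are chosen matters. The proof of Proposition \ref{Check} below provides absolute integer constants $C_1$, $C_2\geq10$ and $s_0$. We put
$$
r=61+2aC_2,\qquad s=\lceil\max(s_0,s_r)\rceil,\qquad\theta=C_1s,\qquad\ell=C_2s.
$$
The numbers $n_0,n_1,n_2$ will be distinct primes depending only on $Y_2$. This fixes $S$ and $T(Z_0)$. Finally $q$ will be very large. From now on, $C$ denotes constants which do not depend on $q$. We take $E$ from Lemma \ref{KazhdanSets} and we put
$$
p=n_0n_1n_2\,q^{26}\,|E|^{C_2}.
$$

\emph{The complex $W$.} Start with $P\sqcup Y$ and a base vertex $o\in Y$. Join $o$ to every vertex of $P$ by a \emph{short edge}. For every tile $\tau$ of $P$, join $o$ to the acute corner of $\tau$ by a new path of $s$ edges, the \emph{stem} of $\tau$. The result $W$ is aspherical, and $Q$ is a free factor of its fundamental group. Let $W_2$ be the same complex with $Y_2$ in place of $Y$. It has at most $Cq^2$ cells.

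\emph{A model of bounded degree.} Choose a spanning tree of $W_2$ containing the short edges and a spanning tree of $Y$. Each remaining edge gives a loop at $o$, and these loops generate a presentation whose relators have length bounded in terms of $Y_2$. Let $L$ be a segment with a copy of one of these loops attached at each vertex. Each relator gives a closed path in $L$ which visits each vertex a bounded number of times. Take $L\times[0,n]$, where $n$ is the number of relators, and attach a polygon along the $i$-th path at height $i$. Triangulate the polygons by zigzag diagonals, and let $Z_1$ be the second barycentric subdivision.

Then $Z_1$ is a simplicial complex with at most $Cq^4$ simplices, and its degree is bounded in terms of $Y_2$ only. The projection to $L$ extends to a homotopy equivalence $Z_1\to W_2$. We denote by $b:Z_1\to W$ its composition with $W_2\to W$. We may take $b$ cellular and such that each closed simplex is sent into an edge, into $Y$, or onto part of a tile and its four short edges. So the image of a simplex, lifted to the space $X$ of Assumption \ref{Setting}, lies in a subcomplex of diameter at most $4$.

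A homotopy inverse $W_2\to Z_1$ sends the generators to $L\times\{0\}$. It sends the $i$-th $2$-cell to the $i$-th polygon together with an annulus of height $i$, that is, to a chain of $\ell^1$-norm at most $Cq^4$ in the universal cover. With Lemma \ref{TwoComplex}, we conclude that $b^*:H^2(W;\pi)\to H^2(Z_1;\pi)$ is an isomorphism for every unitary $\pi$, and that its inverse is induced by an operator
\begin{equation}\label{J}
J:C^2(Z_1;\pi)\longrightarrow Z^2(W;\pi),\qquad\|J\|\leq Cq^6.
\end{equation}

\emph{The sheets.} Take copies of $Z_1$ indexed by $\Z/p$, and orient the triangles of $Z_1$. For each triangle $\sigma$ and each $i$, join the copies $i$ and $i+1$ of $\sigma$ by a tube compatible with the orientations. Triangulate the result in a $\Z/p$-invariant way, by a fixed pattern for each holed triangle and each tube, and let $Z$ be the barycentric subdivision. It is tripartite, its degree is bounded in terms of $Y_2$, and
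\begin{equation}\label{Size}
|Z|\leq Cq^4p\leq Cq^{30+aC_2}.
\end{equation}
In $T(Z)$, there is over each $\sigma$ a connected oriented surface $F_\sigma$ with at most $Cp$ tiles. Its boundary consists of the $p$ copies of $\partial\sigma$.

Let $\Z/p$ act on $Z_0$ by translation on the three sets $\Z/n_i$. This action is transitive on triangles. If the primes $n_i$ are large compared with the degree of $Z$, there is an equivariant type preserving map $Z\to Z_0$ which is injective on closed stars. Indeed, we can choose it on one orbit of vertices at a time, and only boundedly many values are forbidden each time.

Orient the tiles of $P$. For a labelling, let $\nu(\sigma,\tau)$ be the number of tiles of $F_\sigma$ mapped to the tile $\tau$ of $P$, counted with signs.

\begin{lemma}\label{Choice}
For large $q$, there is a labelling such that distinct geodesics of length $s$ in $T(Z)$ have distinct images in $P$, and $\sum_{\sigma,\tau}|\nu(\sigma,\tau)|\leq Cq^6\sqrt p$.
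\end{lemma}

\begin{proof}
The first property fails with probability at most $C/q$, by Lemma \ref{Labels}, \eqref{Size} and the choice of $r$. For the second, give each triangle of $Z$ over $\sigma$ the sign which compares its orientation with the order of the types. In a barycentric subdivision these signs add up to zero. By equivariance, they add up to zero over each triangle of $Z_0$. Hence $\nu(\sigma,\tau)$ has mean zero. It is a sum of at most $Cp$ variables bounded by $1$. Each of them is independent of all but $C$ of the others, since small regions have bounded size. So its variance is at most $Cp$. There are at most $Cq^6$ pairs $(\sigma,\tau)$, and Markov's inequality ends the proof.
\end{proof}

We fix such a labelling.

\emph{The stars.} Say that two tiles of $T(Z)$ are in the same \emph{class} if they lie in the same $F_\sigma$ and map to the same tile of $P$ with the same sign. A \emph{star} consists of a new vertex, its centre, joined by paths of $s$ unit edges to the acute corners of $|E|$ tiles of one class. We attach stars one after the other, and one path at a time. Each path ends at a tile not used before, whose acute corner is at distance more than $\ell$ from the centre in the complex built so far. So no closed geodesic of length at most $\ell$ is ever created.

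A path of length $\ell=C_2s$ meets at most $C_2$ centres, and a ball of radius $\ell$ in $T(Z)$ meets at most $C$ tiles. So at most $C|E|^{C_2}$ tiles are within $\ell$ of a given centre. We can thus continue until at most $C|E|^{C_2}$ tiles are left unused in each class. The resulting complex is $T$. It is connected and locally CAT$(-1)$. We write $F_\sigma^+$ for the union of $F_\sigma$ and its stars.

\emph{The maps.} On each copy of the $1$-skeleton of $Z_1$, let $c_0$ be a cellular approximation of the identification with that $1$-skeleton, preserving each edge. Extend it to a cellular map $c_0:T\to Z_1$ with $c_0(F^+_\sigma)\subset\sigma$. We put $c=b\circ c_0$. This map is onto on fundamental groups.

On $T(Z)$, the map $f$ is the lift to $P$ given by the labelling. Choose for the $j$-th star a translate $E_j=Eh_j$ in $Q$ in such a way that the sets $E_j^{-1}E_j\smallsetminus\{1\}$ are pairwise disjoint. This is possible because centralizers of non-trivial elements are cyclic, and finitely many cosets of cyclic subgroups do not cover $Q$. Index the paths of the $j$-th star by $E_j$, and let $\tau$ be the common image of its tiles. We send the centre to $o$, and the path indexed by $e$ to a loop in $Y$ representing $e$ followed by the stem of $\tau$.

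\subsection{The small cancellation condition}

\begin{proposition}\label{Check}
The data $Y\subset W$ and $c,f:T\to W$ satisfy Assumption \ref{Setting}.
\end{proposition}

\begin{proof}
The space $X$ consists of copies of $\widetilde P$ joined in a tree-like pattern by stems and short edges, whose edges have length $1$. So it is CAT$(-1)$, and it satisfies a linear isoperimetric inequality. Its cells have only two shapes. Hence its CAT$(-1)$ metric and the metric $d$ are comparable with absolute constants, and disjoint closed cells are at distance at least some absolute $\varepsilon_0>0$.

The map $\widetilde T\to X$ is a local isometry. At a centre, this holds because the elements of $E_j$ are distinct. At a corner, it holds because distinct tiles at that corner have distinct images, hence distinct stems. So $\widetilde T$ embeds as a convex subcomplex $U_*$. The constants $\delta$, $\kappa$ and $\theta_0$ of Section \ref{Review} are therefore absolute.

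We claim that $U_*\cap gU_*$ contains no geodesic $\alpha$ of length more than $6s$ if $g\notin K$. It is enough to find a non-trivial arc of $\alpha$ which has the same projection to $T$ as the corresponding arc of $g^{-1}\alpha$, since $\Lambda$ acts freely away from the collapsed points. If $\alpha$ has an arc of length $s$ in a copy of $\widetilde P$, we use Lemma \ref{Choice}. Otherwise $\alpha$ has two consecutive collapsed points in its interior, at distance at most $3s$. At such a point, $\alpha$ enters and leaves by two stems whose relative position is an element of $Q\smallsetminus\{1\}$. This element is the same for $g^{-1}\alpha$, and it lies in exactly one set $E_j^{-1}E_j$. So the two projections of the arc between these points are geodesics of $T$ joining the same two centres. They coincide since $6s\leq\ell$. This proves the claim.

Now let $g\notin K$, and let $y,y'\in\pr_{U_*}(gU_*)$ be at distance at least $\theta_0$. By (H2), they are within $\theta_0+\kappa$ of $gU_*$. By convexity and the CAT$(-1)$ inequality, the geodesic $[y,y']$ is at distance less than $\varepsilon_0$ from $gU_*$, except on two end portions of absolutely bounded length. So $U_*\cap gU_*$ contains points at absolutely bounded distance from $y$ and from $y'$. By the claim, $d(y,y')\leq C_1s$ for an absolute constant $C_1\geq\theta_0$. This is (S1). Since $T$ has no closed geodesic of length at most $\ell=C_2s$, (S2) holds for a large enough absolute constant $C_2$.

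Finally, by Lemma \ref{TZ}, a geodesic of length at most $s$ in $T$ is a union of at most six arcs, each of which is mapped by $c_0$ into a closed simplex. So its image under $\tilde c$ lies in a subcomplex of diameter at most $24$. Cutting $[y,y']$ into such geodesics, we get $d(\tilde cy,\tilde cy')\leq\theta+d(y,y')/10$ for all vertices $y,y'\in U_*$, as soon as $s$ exceeds an absolute constant $s_0$.
\end{proof}

\subsection{The norm estimate}

Let $\maM=\maM(c,f)$. A representation of $\pi_1\maM$ gives local systems on $W$ and $Z_1$. It also gives one on $T$, which is the pull-back under $c$ as well as under $f$.

\begin{proposition}\label{Norm}
For large $q$, the following holds. Let $\pi$ be a unitary representation of $\pi_1\maM$ which is trivial or has no non-zero $Q$-invariant vector. Then
$$
c^*-f^*:H^2(W;\pi)\longrightarrow H^2(T;\pi)
$$
is onto, and its kernel consists of classes represented in the closure of $B^2(W;\pi)$.
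\end{proposition}

\begin{proof}
The local system is trivial on $F_\sigma^+$, since $c_0(F_\sigma^+)\subset\sigma$. So we can define
$$
I:C^2(T;\pi)\longrightarrow C^2(Z_1;\pi),\qquad (Iu)(\sigma)=\frac1p\,u([F_\sigma]).
$$
Let $\Gamma\subset T(Z)$ be the union of the $p$ copies of the $1$-skeleton of $Z_1$. Each $F_\sigma$ is a connected oriented surface, so $I$ identifies $H^2(T(Z),\Gamma;\pi)$ with $C^2(Z_1;\pi)$. The coboundary of a $1$-cochain on $\Gamma$ is sent to the coboundary of its average over the $p$ copies. The stars do not affect $H^2$. Hence $I$ induces an isomorphism $H^2(T;\pi)\to H^2(Z_1;\pi)$. It is inverse to $c_0^*$, because $c_0$ has degree $p$ on $F_\sigma$.

So $JI$ induces the inverse of $c^*$, and $(c^*)^{-1}(c^*-f^*)$ is induced by $1-M$, where
$$
M=JIf^*:Z^2(W;\pi)\longrightarrow Z^2(W;\pi).
$$
The operator $M$ preserves $B^2(W;\pi)$. By the Neumann series, it is enough to show that $\|M\|<1$. In view of \eqref{J}, this follows for large $q$ from
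\begin{equation}\label{Small}
\|If^*\|\leq Cq^{-7}.
\end{equation}

If $\pi$ is trivial, the matrix of $If^*$ has entries $\nu(\sigma,\tau)/p$. So \eqref{Small} follows from Lemma \ref{Choice} and $p\geq q^{26}$.

Assume now that $\pi$ has no $Q$-invariant vector. We view a cochain $u$ on $W$ as an equivariant cochain on the preimage of $W$ in $\widetilde\maM$. The restriction of $f$ to $F_\sigma^+$ lifts to this preimage, since it is homotopic in $\maM$ to the null-homotopic restriction of $c$. Fix a lift $\tilde o$ of $o$, and let $\tilde\tau$ be the lift of $\tau$ reached from $\tilde o$ along its stem. If the centre of the $j$-th star is sent to $g\tilde o$, then its tiles are sent to the tiles $ge\tilde\tau$, $e\in E_j$, all with the same sign. Their contribution to $(f^*u)([F_\sigma])$ is
$$
\pm\,\pi(g)\sum_{e\in E}\pi(e)\,\pi(h_j)u(\tilde\tau),
$$
which has norm at most $q^{-11}|E|\,\|u\|$. The surface $F_\sigma$ has at most $Cp$ tiles and at most $Cq^2$ classes. Adding the unused tiles, we get
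$$
\|(If^*u)(\sigma)\|\leq C\Big(q^{-11}+\frac{q^2|E|^{C_2}}p\Big)\|u\|\leq Cq^{-11}\|u\| .
$$
There are at most $Cq^4$ triangles $\sigma$, and \eqref{Small} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Step}]
By Proposition \ref{Check} and Theorem \ref{Torus}, $\maM$ is a finite aspherical $3$-complex whose fundamental group is hyperbolic and contains $Q$. Apply Lemma \ref{Absorb} with $H=Q$. We get a finite aspherical complex $Y'$, obtained from $\maM$ by attaching $2$-cells, whose fundamental group is an infinite hyperbolic quotient of $Q$. This group is Kazhdan.

Since $Q$ maps onto $\pi_1Y'$, every unitary representation of $\pi_1Y'$ is the sum of a trivial one and one without $Q$-invariant vectors. So we may assume that $\pi$ is as in Proposition \ref{Norm}. Consider the exact sequence
$$
H^2(\maM;\pi)\longrightarrow H^2(W;\pi)\xrightarrow{\,c^*-f^*\,}H^2(T;\pi)\longrightarrow H^3(\maM;\pi)\longrightarrow H^3(W;\pi).
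$$
The last term is $H^3(Y;\pi)=0$, so $H^3(\maM;\pi)=0$. As $Y'$ has the same $3$-cells as $\maM$, we get $H^3(Y';\pi)=0$. Thus $Y'$ is admissible.

The restriction to $W$ of a class in $H^2(Y';\pi)$ lies in the kernel of $c^*-f^*$. So its restriction to $Y$ is represented in the closure of $B^2(Y;\pi)$. Now for a Kazhdan group of type $FP_\infty(\Q)$, the second cohomology with any unitary coefficients is Hausdorff. This is the case $n=1$ of the theorem that $(T_n)$ makes $H^{n+1}$ Hausdorff, see \cite[Section 1]{BSsurvey} and \cite{BN}. So $B^2(Y;\pi)$ is closed and the restricted class is zero.
\end{proof}

\section{The limit group}\label{Limit}

\begin{proof}[Proof of Theorem \ref{Main}]
There is a finite aspherical $2$-complex $Y^0$ whose fundamental group $Q_0$ is an infinite hyperbolic Kazhdan group; one can take the graphical small cancellation groups of \cite{OW}. This complex is admissible. Enumerate $Q_0$ as $g_1,g_2,\dots$

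Given an admissible $Y^{i-1}$, apply Theorem \ref{Step}. If the image of $g_i$ in the new group is non-trivial, its normal closure is non-cyclic, and we apply Lemma \ref{Absorb} to this normal closure. This only adds $2$-cells, so it preserves admissibility. Call the resulting complex $Y^i$.

The union of the $Y^i$ is an aspherical complex of dimension $3$. Its fundamental group $G$ is the direct limit of the quotients $\pi_1Y^i$ of $Q_0$. So $G$ is finitely generated, Kazhdan, and normally generated by each of its non-trivial elements. If $G$ were finite, it would be finitely presented, hence equal to one of the infinite groups $\pi_1Y^i$. So $G$ is infinite.

Let $\pi$ be a unitary representation of $G$. Then $H^1(G;\pi)=0$ by property (T). For $n\geq2$, we use Milnor's exact sequence
$$
0\longrightarrow{\varprojlim}^1H^{n-1}(Y^i;\pi)\longrightarrow H^n(G;\pi)\longrightarrow\varprojlim H^n(Y^i;\pi)\longrightarrow0 .
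$$
The groups $H^j(Y^i;\pi)$ vanish for $j=1$ and for $j\geq3$. For $j=2$, all the bonding maps are zero by Theorem \ref{Step}. So both outer terms vanish.
\end{proof}

\begin{remark}\label{Sharp}
Let $G$ be any infinite group with $H^n(G;\pi)=0$ for all $n\geq1$ and all unitary $\pi$. Then $G$ has no finite classifying space. Indeed, the Euler characteristic would be $1$ when computed with trivial coefficients and $0$ when computed with $\ell^2$-Betti numbers. In particular our group differs from all the groups $\pi_1Y^i$, so it is not finitely presented.

Nor can $G$ have an aspherical presentation with a finite number $k$ of generators. Since $H^1(G;\mathbb C)=0$, there would be at least $k$ relators. The vanishing of $H^2(G;\ell^2G)$ would then give a bounded equivariant surjection $(\ell^2G)^k\to(\ell^2G)^k$ which kills the non-zero submodule of $1$-coboundaries. This contradicts the additivity of the von Neumann dimension.
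\end{remark}

\end{document}
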